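\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[headings]{fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Qb}{\bar{\mathbb Q}}
\newcommand{\oo}{\mathcal O}
\newcommand{\ab}{\mathrm{ab}}
\newcommand{\Ztr}{\Z^{\mathrm{tr}}}
\newcommand{\bA}{\mathbf A}
\newcommand{\pp}{\mathfrak p}
\newcommand{\e}{\varepsilon}
\newcommand{\Gal}{\mathrm{Gal}}

\title[Rings of $S$-integers of abelian extensions]
{$\Z$ is diophantine over any ring of $S$-integers of any abelian extension of $\Q$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $N\ge1$ we construct one polynomial that gives a diophantine definition of $\Z$ over $\oo_L[1/N]$ for all abelian extensions $L$ of $\Q$. Thus already the existential theory of these rings is undecidable. We also show that $\Z$ is diophantine over $\oo_L[1/N]$ when $L$ is the maximal abelian extension of an arbitrary totally real number field, and in that case we determine all diophantine sets.
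\end{abstract}

\maketitle
\tableofcontents

\section{Our main results}

Mazur, Rubin and Shlapentokh \cite{MRS26} proved that one first-order formula defines $\Z$ in the ring of integers $\oo_L$ of every abelian extension $L$ of $\Q$.\footnote{Springer \cite{Sp} had treated a class of fields that includes $\Q^{\ab}$.} We make the definition existential, and we allow any finite set $S$ of rational primes in denominators.

\begin{theorem}\label{thm:main}
For every $N\ge1$ there is a polynomial $F(x,\bar z)$ with integer coefficients such that for \emph{any} abelian extension $L$ of $\Q$, with $R=\oo_L[1/N]$,
\[
\Z=\{x\in R: F(x,\bar z)=0\text{ has a solution in }R\}.
\]
In particular, Hilbert's Tenth Problem over $R$ is unsolvable.
\end{theorem}

The base field can be any totally real number field $K$. Note that $K^{\ab}$ has degree $2^{[K:\Q]}$ over its maximal totally real subfield.

\begin{theorem}\label{thm:K}
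Let $L$ be an abelian extension of a totally real number field $K$. Suppose that $L$ is totally real, or CM, or equal to $K^{\ab}$. Then $\Z$ is diophantine over $\oo_L[1/N]$ for every $N\ge1$.
\end{theorem}

We also obtain the analogue of the Davis--Putnam--Robinson--Matiyasevich theorem.

\begin{theorem}\label{thm:dprm}
Let $K$ be a totally real number field and $R=\oo_{K^{\ab}}[1/N]$. A subset of $R^k$ is diophantine over $R$ if and only if it is listable and stable under an open subgroup of $\Gal(K^{\ab}/K)$.
\end{theorem}

The closest earlier existential results concern abelian extensions of $\Q$ with finitely many ramified primes. Shlapentokh \cite{Sh07} treated rings of $S$-integers of such fields by norm equations. For their rings of integers one combines \cite{Sh09} with theorems of Kato, Ribet and Rohrlich. The general result of \cite{MRS24} assumes an abelian variety of positive rank that gains no rank in $L$. Theorem~\ref{thm:main} proves the conjecture of \cite{MRS24,MRS26} on subfields of index $7$, $11$ or $13$ in $\Q^{\ab}$, in its stronger form. We do not settle Hilbert's Tenth Problem for the field $\Q^{\ab}$, nor do we treat the remaining subfields of $K^{\ab}$ or arbitrary base fields.

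In Sections \ref{sec:S} and \ref{sec:K} we reduce Theorems \ref{thm:main} and \ref{thm:K} to the following statement, proved in Section~\ref{sec:tr}, about the ring $\Ztr$ of all totally real algebraic integers.

\begin{proposition}\label{prop:tr}
There is a system of polynomial equations over $\Z$ in variables $x,\bar z$ such that every solution in $\Ztr$ has $x\in\Z$, and every $x\in\Z$ extends to a solution in $\Z$.
\end{proposition}

The removal of denominators depends on the extension being abelian: all places above a given prime then have the same decomposition group. By contrast, for $N>1$ points over $\Ztr[1/N]$ obey a local-global principle \cite{MB}.

\section{Background terminology}

A subset of $R^k$ is {\it diophantine} over $R$ if it is a projection of the solution set of a finite system of polynomial equations with coefficients in $R$. {\it Listable} means recursively enumerable.

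We fix $K$, $N$, and distinct odd primes $r,r'$ not dividing $N$. For a field $F\subset\Qb$ put $R_F=\oo_F[1/N]$. Let $\Gamma\subset\Gal(K^{\ab}/K)$ be generated by the complex conjugations $c_v$, one for each real place $v$ of $K$. This is a finite group of exponent $2$, and its fixed field $\bA$ is the maximal totally real subfield of $K^{\ab}$. Define $\chi:\Gamma\to\{\pm1\}$ by $\gamma(i)=\chi(\gamma)i$, and for nonzero $z\in K^{\ab}$ put
\[
z^\chi=\prod_{\gamma\in\Gamma}\gamma(z)^{\chi(\gamma)}.
\]
Each $c_v$ inverts $z^\chi$, so all archimedean absolute values of $z^\chi$ are $1$.

Sums over $v$ run over the places of a number field $F$ containing the numbers in question, with weights $d_v=[F_v:\Q_v]/[F:\Q]$. The {\it height} is $h(z)=\sum d_v\log\max(1,|z|_v)$, with $h(\infty)=0$. For nonzero $z\in R_{\Qb}$ put
\[
\nu(z)=-\sum_{v\nmid N\infty}d_v\log|z|_v.
\]
Then $0\le\nu(z)\le h(z)$, $\nu(zz')=\nu(z)+\nu(z')$, and $\nu(r)=\log r>1$.

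A root of unity $\zeta\equiv1\pmod{rR_{\Qb}}$ equals $1$, because $(\zeta-1)/r$ is an algebraic integer with all conjugates inside the unit circle.

\begin{lemma}\label{lem:finite}
Let $Z$ be a locally closed subvariety of an affine space over $\Qb$, and $W:Z\to\mathbb A^m$ a morphism with finite fibres. Then the coordinates of $z\in Z(\Qb)$ have height $O(1+\max_jh(W_j(z)))$.
\end{lemma}

\begin{proof}
We may assume $Z$ irreducible. Each coordinate is a root of a polynomial whose coefficients are polynomials in $W$, with leading coefficient not identically zero on $Z$. This gives the bound where the leading coefficients do not vanish. Now use induction on $\dim Z$.
\end{proof}

\begin{definition}[Tests]
Let $\Lambda\subset B\subset R_{\Qb}$ be rings and $X\subset\Qb$. A {\bf $(\Lambda,B)$-test for $X$} is a finite system of polynomial equations over $\Lambda$ in variables $x,\bar z$ such that
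\begin{itemize}
\item every solution in $B$ has $x\in X$, and
\item every $x\in\Z$ extends to a solution in $\Lambda$.
\end{itemize}
\end{definition}

A $(\Lambda,B)$-test for $\Z$ defines $\Z$ over every ring between $\Lambda$ and $B$. Proposition~\ref{prop:tr} provides a $(\Z,\Ztr)$-test for $\Z$.

\begin{remark}\label{rem:tests}
(1) In any subring of $R_{\Qb}$ we have $z\ne0$ if and only if $z$ divides some $(rz_1-1)(r'z_2-1)$ (cf.\ \cite{Den}). Indeed, such a product is never zero, a nonzero $z$ divides a positive integer, and every positive integer divides such a product with $z_1,z_2\in\Z$. So tests may use inequations and variables in the fraction field.

(2) Let $\theta$ be a root of a monic polynomial over $\Lambda$ that is irreducible over the fraction field of $B$. Tests may use variables in $B[\theta]$ and their norms, by writing everything in coordinates. Solutions in $\Lambda$ then correspond to solutions in $\Lambda[\theta]$.

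(3) If $X\supset K$ is a field and $\Lambda\supset R_K$, we may assume that every $x\in R_K$ extends to a solution in $\Lambda$. To arrange this, write $x_0x=\sum x_j\kappa_j$ with $x_0\ne0$, where $(\kappa_j)$ is a $\Z$-basis of $\oo_K$, and apply the given test to $x_0$ and the $x_j$.
\end{remark}

\section{Passage from $S$-integers to totally real integers}\label{sec:S}

Let $\mathcal T$ be the set of primes of $K$ dividing $rN$. Fix a prime $\ell$ that does not divide $q(q-1)$ for the norm $q$ of any $\pp\in\mathcal T$. By local class field theory, the ramification indices of these primes in finite abelian extensions of $K$ are prime to $\ell$.

Let $g\in\oo_K[X]$ be monic of degree $\ell$ and Eisenstein at some $\pp\in\mathcal T$, let $g(\theta)=0$, and let $K\subset F\subset K^{\ab}$. At a place $v\mid\pp$ the valuation of $\theta$ has order $\ell$ modulo the value group of $F$. Hence $g$ is irreducible over $F$, each place $v\mid \pp$ of $F$ has just one extension to $F(\theta)$, and
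\begin{equation}\label{eq:eis}
|g(z)|_v=\max(|z|_v^\ell,|g(0)|_v)\qquad(z\in F).
\end{equation}

We fix monic polynomials $g_0$ and $g_\pp$ (for $\pp\mid N$) of degree $\ell$ over $\oo_K$, with totally real roots, such that
\begin{itemize}
\item $g_0$ is Eisenstein at all primes of $\mathcal T$;
\item $g_\pp$ is Eisenstein at all primes of $\mathcal T\setminus\{\pp\}$ and has $\ell$ distinct roots in $K_\pp$.
\end{itemize}
They exist because the conditions at finite primes hold on a coset of a subgroup of finite index in $\oo_K^\ell$, while the real polynomials with $\ell$ distinct real roots contain arbitrarily large balls, centred at $\prod_{j=1}^\ell(X-jM)$ with $M$ large.

\begin{proposition}\label{prop:H}
There are a monic $g\in\Z[X]$ without rational roots and an integer $C\ge1$ such that $h(x)\le C(1+\nu(g(x)))$ for all $x\in R_{K^{\ab}}$ with $g(x)\ne0$.
\end{proposition}

\begin{proof}
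For $c\in\oo_{K^{\ab}}$ and $\mathbf x=(x_\gamma)\in\Qb^\Gamma$ put $w_c(\mathbf x)=\prod_\gamma g_0(x_\gamma+\gamma c)^{\chi(\gamma)}$. Consider the equations $w_c(\mathbf x)w_0(\mathbf x')=w_c(\mathbf x')w_0(\mathbf x)$, with denominators cleared. All of them follow from those with $c$ in some finite set $\mathcal C\ni0$.

The map $(w_c/w_0)_{c\in\mathcal C}$ is injective on the set where no $g_0(x_\gamma+\gamma c)$ with $c\in\mathcal C$ vanishes. Indeed, the vectors $(\gamma c)_\gamma$ with $c\in\oo_{K^{\ab}}$ are Zariski dense, by independence of characters. So if $\mathbf x$ and $\mathbf x'$ have the same image, then $\prod g_0(x_\gamma+Y_\gamma)^{\chi(\gamma)}$ and $\prod g_0(x'_\gamma+Y_\gamma)^{\chi(\gamma)}$ are proportional as functions of independent variables $Y_\gamma$. This forces $\mathbf x=\mathbf x'$.

Now take $x_\gamma=\gamma x$, so that $w_c/w_0=(g_0(x+c)/g_0(x))^\chi$. This number has absolute value $1$ at the archimedean places. By \eqref{eq:eis} it is bounded at the places above $N$. Therefore
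\[
h(w_c/w_0)\le|\Gamma|\bigl(\nu(g_0(x+c))+\nu(g_0(x))\bigr)+O(1).
\]
Let $g$ be the product of all conjugates over $\Q$ of the polynomials $g_0(X+c)$ with $c\in\mathcal C$, and apply Lemma~\ref{lem:finite}. Since $g_0$ has no root in $K^{\ab}$, $g$ has no rational root.
\end{proof}

Put $G=(rg)^{2C+1}$. The congruence in the next definition is a standard device; see \cite{DL,Den,MRS23}.

\begin{definition}[Certificates]
A pair of units $(\e,\delta)$ of a subring of $R_{\Qb}$ containing $x$ is a {\bf certificate} for $x$ if, in that ring,
\[
\e\ne1,\qquad G(x)\mid\e-1,\qquad\delta\equiv1+x(\e-1)\pmod{(\e-1)^2}.
\]
\end{definition}

These conditions imply $\e\equiv\delta\equiv1\pmod r$. Suppose that $x\in\Z$, that $F$ is a number field, and that $\e_0\in R_F^\times$ has infinite order. If $\e$ is a sufficiently divisible power of $\e_0$, then $(\e,\e^x)$ is a certificate for $x$ in any prescribed subring of finite index in $R_F$.

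\begin{lemma}\label{lem:fix}
Let $(\e,\delta)$ be a certificate for $x\in R_{K^{\ab}}$. If an automorphism $\sigma$ of $\Qb$ fixes both $\e$ and $\delta$, or inverts both, then $\sigma x=x$.
\end{lemma}

\begin{proof}
Modulo $(\e-1)^2$ we have $\e^{-1}-1\equiv1-\e$ and $\delta^{-1}-1\equiv1-\delta$. So in both cases applying $\sigma$ to the congruence gives $\e-1\mid x-\sigma x$. If $\sigma x\ne x$, then
\[
2h(x)+\log2\ge\nu(x-\sigma x)\ge\nu(G(x))\ge(2C+1)(1+\nu(g(x))),
\]
contrary to Proposition~\ref{prop:H}.
\end{proof}

\begin{proposition}\label{prop:CM}
There is an $(R_K,R_{\bA(i)})$-test for $\bA$.
\end{proposition}

\begin{proof}
Let $g_0(\theta)=0$. Require a certificate $(\e,\delta)$ for $x$ in $R_{\bA(i)}[\theta]$ whose entries have norm $1$ to $\bA(i)$. Every $x\in\Z$ passes, since by Dirichlet's theorem the totally real field $K(\theta)$ has units of infinite order with norm $1$ to $K$.

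Conversely, the places of $\bA(i)$ above $N$ extend uniquely to $\bA(i,\theta)$, so $\e$ has absolute value $1$ at these places. Thus $\e$ is an algebraic unit in a CM field. Then $\bar\e/\e$ is a root of unity congruent to $1$ modulo $r$, so $\bar\e=\e$. Likewise $\bar\delta=\delta$, and Lemma~\ref{lem:fix} gives $\bar x=x$.
\end{proof}

For $\pp\mid N$ let $\bA(\pp)$ be the decomposition field of $\pp$ in $\bA/K$. Every $K$-embedding into $\bar K_\pp$ maps it into $K_\pp$. The next proof uses an invariance property that is familiar for Gauss sums.

\begin{proposition}\label{prop:dec}
For each $\pp\mid N$ there is an $(R_K,R_\bA)$-test for $\bA(\pp)$.
\end{proposition}

\begin{proof}
Let $g_\pp(\theta)=0$, and let $\eta^2$ be a negative integer that is a square in $K_\pp$. Note that $\bA(\eta)=\bA(i)$. Require a certificate $(\e,\delta)$ for $x$ in $R_\bA[\theta,\eta]$ whose entries have norm $1$ both to $\bA(\theta)$ and to $\bA(\eta)$.

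The prime $\pp$ splits completely in $F=K(\theta,\eta)$. Let $z$ generate a positive power of one prime $\mathfrak P\mid\pp$ of $F$. Put $z_1=z^\ell/\mathrm N_{F/K(\eta)}z$ and $\e_0=z_1/\bar z_1\in R_F^\times$. Both norms of $\e_0$ are $1$, and its valuation at $\mathfrak P$ is positive. Hence every $x\in\Z$ passes.

Conversely, take any solution. Then $|\e|_v=1$ for all $v\nmid\pp$. At archimedean places this follows from the first norm condition, at places above $N$ from the second, and elsewhere from $\e\in R_{\Qb}^\times$.

Let $\sigma$ lie in the decomposition group of $\pp$ in $\Gal(\bA(\eta)/K)$, and extend it so that it fixes $\theta$. Let $\iota:\bA(\theta,\eta)\to\bar K_\pp$ be \emph{any} $K$-embedding. Since $\bA(\eta)/K$ is abelian, there is $\sigma'\in\Gal(\bar K_\pp/K_\pp)$ with $\iota\sigma=\sigma'\iota$ on $\bA(\eta)$. This equality also holds on $\theta$, because $\iota\theta\in K_\pp$. So $\sigma$ fixes every place above $\pp$.

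It follows that $\sigma\e/\e$ has absolute value $1$ at all places. It is therefore a root of unity, and the congruence modulo $r$ gives $\sigma\e=\e$. Likewise $\sigma\delta=\delta$. By Lemma~\ref{lem:fix}, $\sigma x=x$.
\end{proof}

We can now use quadratic forms in the manner of J.~Robinson \cite{Rob}.

\begin{proposition}\label{prop:int}
There is an $(R_K,R_\bA)$-test for $\oo_\bA$.
\end{proposition}

\begin{proof}
It suffices to enforce integrality above one prime $\pp\mid N$ at a time. Choose $a,b\in\oo_K$ such that the quaternion algebra $(a,b)_K$ is ramified exactly at $\pp$ and one other finite prime. Then $a$ is a nonsquare at both primes. Choose an integer $m\ge1$ such that this remains true for all elements of $a+m^2\Z$. Then choose $k$ such that $a+m^2x^{2k}$ is a nonzero square for every nonintegral $x\in K_\pp$. Require
\[
ay_1^2+by_2^2-aby_3^2=(a+m^2x^{2k})y_0^2,\qquad y_0\ne0,
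\]
and subject $x,y_0,\dots,y_3$ to the test of Proposition~\ref{prop:dec}, modified as in Remark~\ref{rem:tests}(3).

The equation says that $a+m^2x^{2k}$ is the square of a pure quaternion. For $x\in\Z$ it is solvable, since $K(\sqrt{a+m^2x^{2k}})$ embeds in the algebra. Conversely, each $K$-embedding into $\bar K_\pp$ carries $x,y_0,\dots,y_3$ into $K_\pp$. In a division algebra over $K_\pp$, the square of a pure quaternion is never a nonzero square of $K_\pp$. So the image of $x$ is integral.
\end{proof}

\section{Passage from $K^{\ab}$ to its maximal totally real subfield}\label{sec:K}

In this section $B=R_{K^{\ab}}$.

\begin{proposition}\label{prop:ab}
There is a $(B,B)$-test for $\bA$.
\end{proposition}

Every proper subgroup of $\Gamma$ lies in the kernel of a nontrivial character $\omega$. So we fix $\omega$, and look for a test forcing $\omega$ to be nontrivial on the stabilizer of $x$.

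Put $\psi=\chi\omega$. Choose $a\in K$ with sign $\psi(c_v)$ at each real place $v$, such that all primes of $\mathcal T$ are inert in $E=K(\sqrt a)$. Then $\Gamma$ acts on $\sqrt a$ through $\psi$. As $\omega\ne1$, the field $E$ has a real place, so it has units of infinite order with norm $1$ to $K$. Let $E^1$ be the group of all elements of norm $1$, and let $\beta\mapsto\beta'$ be the conjugation of $E/K$.

We use the twisted action $\gamma*z=\gamma(z)^{\psi(\gamma)}$, which is trivial on $E^1$. For $\beta\in E\setminus K$ put $m_\beta(y)=(y-\beta)/(y-\beta')$. Then $m_\beta(\gamma y)=\gamma*m_\beta(y)$ and $m_\beta(\mathbb P^1(K))=E^1$. Let
\[
\varphi(y)=y+\frac1{1-y}+\frac{y-1}y,\qquad
\Phi=m_{\varphi(\beta)}\circ\varphi\circ m_\beta^{-1}.
\]
The map $\varphi$ is the quotient of $\mathbb P^1$ by the automorphism $y\mapsto1/(1-y)$ of order $3$. So $\Phi$ has degree $3$, fixes $0$ and $\infty$, and commutes with the twisted action. It is totally ramified over two points $b_1,b_2$, the images of $3e^{\pm\pi i/3}$ under $m_{\varphi(\beta)}$, and unramified elsewhere.

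We choose $\beta$ so that $\varphi(\beta)\notin K$, $b_1,b_2\notin\{0,\infty\}$, and $b_1/b_2$ is not a root of unity. This is possible because the pairs $(\beta,\beta')$ are Zariski dense, and $b_1/b_2$ is a nonconstant rational function of this pair with values in a fixed number field.

\begin{lemma}\label{lem:fibres}
Let $\mathcal P\subset E^1$ be a sufficiently large finite set, let $s\le|\Gamma|$, and let $e_1,\dots,e_s\in\{\pm1\}$. Let $Z$ be the variety of tuples $(\tau_j,u_{p,j})_{j\le s,\,p\in\mathcal P}$ with the $\tau_j$ distinct and nonzero and $\Phi(u_{p,j})=p\tau_j$. Then the map $\bigl(\prod_ju_{p,j}^{e_j}\bigr)_{p\in\mathcal P}$ has finite fibres on $Z$.
\end{lemma}

\begin{proof}
Suppose a fibre contains an irreducible curve. Let $k$ be an algebraic closure of its function field, with a nonzero derivation $\partial$. Put $\lambda_j=e_j\partial\tau_j/\tau_j$ and $I=\{j:\lambda_j\ne0\}$. The function $u_{p,j}$ is nonconstant exactly when $j\in I$, so $I$ is nonempty. With $\Psi(u)=\Phi(u)/(u\Phi'(u))$, logarithmic differentiation gives
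\begin{equation}\label{eq:zeros}
\sum_{j\in I}\lambda_j\Psi(u_{p,j})=0\qquad(p\in\mathcal P).
\end{equation}

Now regard $p$ as a variable. The equations $\Phi(u_j)=p\tau_j$ for $j\in I$ define a finite flat cover $Y$ of degree $3^{|I|}$ of the projective $p$-line over $k$. As $b_2/b_1$ has infinite order, there is $j_0\in I$ with $\tau_{j_0}b_2/b_1\ne\tau_j$ for all $j\in I$. At every point above $p=b_1/\tau_{j_0}$, the function $\Psi(u_{j_0})$ has a pole and the other $\Psi(u_j)$ are finite.

So $\sum\lambda_j\Psi(u_j)$ vanishes identically on no component of $Y$. On the normalization of $Y$ it has at most $s3^s\deg\Psi$ poles, and hence at most that many zeros. For large $\mathcal P$ this contradicts \eqref{eq:zeros}.
\end{proof}

\begin{lemma}\label{lem:bounded}
There are a diophantine set $U\subset B^\times\setminus\{1\}$ and an integer $D\ge1$ such that $U$ contains all but finitely many elements of $E^1\cap\oo_E$, and $D\tau^{\pm1}$ are algebraic integers for all $\tau\in U$.
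\end{lemma}

\begin{proof}
It suffices to bound $|\tau|_v^{\pm1}$ above one prime $\pp\mid N$, say of residue characteristic $p$. The extension $E_\pp/K_\pp$ is unramified quadratic. So $E_\pp^\times$ has a character of order $p$ that is not Galois invariant: take one on $(1+\pp\oo_{E_\pp})/(1+\pp^2\oo_{E_\pp})$ and extend it. It defines a cyclic extension of $E_\pp$ of degree $p$ that is not contained in $K_\pp^{\ab}$.

By a theorem of Saltman (\cite{Sal}; see also \cite[Ch.~5]{JLY}), there is a monic $F(\bar s,Y)\in\Q(s_1,\dots,s_m)[Y]$ with Galois group $\Z/p\Z$ such that every cyclic extension of degree $p$ in characteristic zero is the splitting field of a specialization of $F$. Choose $\bar z\in E_\pp^m$ such that $F(\bar z,Y)$ has a root outside $K_\pp^{\ab}$. By Krasner's lemma this root has positive distance from $K_\pp^{\ab}$, so the property persists on a neighbourhood of $\bar z$ in $\bar K_\pp^m$. We may thus take $\bar z=\bar z_0+\varphi(\beta)\bar z_1$ with $\bar z_0,\bar z_1\in K^m$.

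Require that $\tau=m_{\varphi(\beta)}(t)$ with $t\in K^{\ab}$, and that $F(\bar z_0+t\bar z_1,Y)$ be defined and split over $K^{\ab}$. The last condition holds for all but finitely many $t\in K$. It keeps the image of $t$ under every $K$-embedding into $\bar K_\pp$ outside fixed neighbourhoods of $\varphi(\beta)$ and its conjugate. This bounds $|\tau|_v^{\pm1}$.
\end{proof}

Call $\tau\in U$ {\it admissible} if for each $p\in\mathcal P$ there is $u_p\in K^{\ab}$ with $\Phi(u_p)=p\tau$. This is a diophantine condition. It holds for all but finitely many $\tau\in E^1\cap\oo_E$, because the fibres of $\varphi$ over $\mathbb P^1(K)$ are defined over cyclic extensions of $K$.

\begin{lemma}\label{lem:adm}
There is a constant $C'$ with the following property. If $\tau$ is admissible and $\omega$ is trivial on $H=\{\gamma:\gamma*\tau=\tau\}$, then $h(\tau)\le C'$.
\end{lemma}

\begin{proof}
Since $\Phi(\infty)=\infty$, the equation $\Phi(u_p)=p\tau$ is a cubic for $u_p$ with constant leading coefficient, and its other coefficients have bounded denominators. So $u_p$ has bounded denominator. The same holds for $1/u_p$, since $\Phi(0)=0$. Hence $u_p^\chi$ has bounded height.

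The $2$-group $H$ acts on $\Phi^{-1}(p\tau)$ and commutes with a transitive group of order $3$, so it acts trivially. Therefore
\[
u_p^\chi=\prod_{\gamma\in\Gamma}(\gamma*u_p)^{\omega(\gamma)}
=\Bigl(\prod_{\gamma\in\Gamma/H}(\gamma*u_p)^{\omega(\gamma)}\Bigr)^{|H|}.
\]
The tuple $(\gamma*\tau,\gamma*u_p)_{\gamma\in\Gamma/H,\,p\in\mathcal P}$ lies on the variety $Z$ of Lemma~\ref{lem:fibres}, and its image has bounded height. Lemma~\ref{lem:finite} now bounds $h(\tau)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:ab}]
Choose $j$ with $j\log r>C'+\log2$. Require a certificate $(\e,\delta)$ for $x$ in $B$ such that $r^j\mid\e-1$ and $\e\delta^k$ is admissible for $2\le k\le|\Gamma|+1$. For $x\in\Z$ the exponents $1+kx$ are nonzero, so a suitable power of a unit of infinite order in $E^1\cap\oo_E$ gives a solution.

Conversely, given a solution, let $H$ be the stabilizer of $(\e,\delta)$ under the twisted action. An element $\gamma\notin H$ fixes $\e\delta^k$ for at most one $k$, because the units congruent to $1$ modulo $r$ form a torsion-free group. So one of the admissible elements $\tau=\e\delta^k$ has stabilizer exactly $H$. Moreover $h(\tau)\ge\nu(\tau-1)-\log2>C'$. By Lemma~\ref{lem:adm}, $\omega$ is nontrivial on $H$, and by Lemma~\ref{lem:fix}, $H$ fixes $x$. Imposing these conditions for all $\omega\ne1$ gives the test.
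\end{proof}

\section{Proof of Proposition \ref{prop:tr}}\label{sec:tr}

We use a height inequality that can hold only for a countable set of rational parameters. The model is Lesieutre's real divisor \cite{Les} that is nef on a very general member of a family of surfaces but not on countably many special members. Our recurrence is of the kind produced by singularity confinement \cite{GRWMS}. Al-Ghassani and Halburd \cite{AH} studied confinement one absolute value at a time. Height comparisons were used to prove undecidability over $\Q$ in \cite{GPV}.

Put $f(X)=X^3-X$, $\rho=f'/f$, $\lambda=(3+\sqrt5)/2$ and $\mu=\lambda^{-1}=3-\lambda$. Consider
\begin{equation}\label{eq:rec}
x_{n+1}=x_{n-1}+a_n\rho(x_n),\qquad a_{n+1}+3a_n+a_{n-1}=0,
\end{equation}
and write $\Delta_n=h(x_{n+1})-3h(x_n)+h(x_{n-1})$. The constants $C_0,C_1,\dots$ below are absolute positive integers.

\begin{lemma}\label{lem:conf}
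Let the $a_j$ be algebraic, with $a_{n-1}a_{n+1}\ne0$. Let $x_{n-2},\dots,x_{n+1}\in\Qb$ and $x_{n+2}\in\Qb\cup\{\infty\}$ satisfy \eqref{eq:rec}, with $f(x_{n-1})f(x_n)\ne0$. Then
\[
\Delta_{n+1}\le\Delta_{n-1}+C_0(1+h(a_{n-1})+h(a_n)).
\]
If instead the $x_j$ lie in $\Qb(T)$ and $h$ denotes degree, then $\Delta_{n+1}\le\Delta_{n-1}$.
\end{lemma}

\begin{proof}
Write $(x,y,z)=(x_{n-1},x_n,x_{n+1})$ and $(a,b,c)=(a_{n-1},a_n,a_{n+1})$. Put
\[
U=f(x),\quad V=yf(x)-af'(x),\quad U'=f(z),\quad V'=yf(z)+cf'(z).
\]
Then $x_{n-2}=V/U$ and $x_{n+2}=V'/U'$, and $(U',V')\ne(0,0)$. Fix a place. Let $\kappa=2$ if it is archimedean and $\kappa=1$ otherwise, and let $\|t\|=\max(1,|t|)$. We write $\ll$ for inequality up to a factor that is an absolutely bounded power of $\kappa\max(1,|a|,|b|,|1/a|,|1/2|)$. We claim that
\begin{equation}\label{eq:local}
\frac{\max(|U'|,|V'|)}{\|z\|^3}\ll\frac{\max(|U|,|V|)}{\|x\|^3}.
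\end{equation}
Summing the logarithm over all places bounds $h(x_{n+2})-3h(z)-h(x_{n-2})+3h(x)$, which is $\Delta_{n+1}-\Delta_{n-1}$. Over $\Qb(T)$ the implied factors are $1$. So the claim proves the lemma.

If $|x|>\kappa$ then $|x|^3\ll|f(x)|$. If $|x|\le\kappa$ we use $2=(3x^2-2)f'(x)-9xf(x)$. In both cases, since $af'(x)=yU-V$,
\begin{equation}\label{eq:lower}
\|x\|^3\ll\max(|f(x)|,|f'(x)|)\ll\|y\|\max(|U|,|V|).
\end{equation}
If $|y|\le\kappa$, the left side of \eqref{eq:local} is $\ll1$ and we are done.

Suppose $|y|>\kappa$. Put $s=z-x$ and $e=2b/(y^2-1)$, so that $ys=3b+e$. Then $|s|,|e|\ll1/|y|$, and hence $\|x\|\ll\|z\|$. Using $a+3b+c=0$ we find
\begin{align*}
U'-U&=sf'(x)+s^2(3x+s),\\
V'-V&=ef'(x)+s\bigl(ys(3x+s)+3c(2x+s)\bigr).
\end{align*}
Both are $\ll\|x\|^2/|y|$ in absolute value, so \eqref{eq:local} follows from \eqref{eq:lower}.
\end{proof}

\begin{lemma}\label{lem:rigid}
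Let $a_1,a_2,x_0,\dots,x_3\in\Qb$ satisfy the first equation of \eqref{eq:rec} for $n=1,2$, with $f(x_1)f(x_2)\ne0$, and extend $(a_n)$ by the second. Suppose that for some real $W$,
\[
\max(1,h(a_1),h(a_2),\Delta_1,\Delta_2)\le W,\qquad h(x_1)+C_1W\le\mu h(x_0).
\]
Then $a_n=0$ for some $n\ge1$.
\end{lemma}

\begin{proof}
Suppose not. Continue the sequence $(x_n)$ by \eqref{eq:rec}. If we reach an index $J$ with $f(x_J)=0$, put $x_{J+1}=\infty$ and stop. We have $h(a_n)\le4nW$, so Lemma~\ref{lem:conf} gives $\Delta_n\le C_2n^2W$ whenever $\Delta_n$ is defined.

The numbers $D_n=h(x_{n+1})-\mu h(x_n)$ satisfy $D_n=\lambda D_{n-1}+\Delta_n$. If $C_1\ge1+C_2\sum_{j\ge1}j^2\mu^j$, then
\[
\mu^nD_n=D_0+\sum_{j=1}^n\mu^j\Delta_j\le-1.
\]
Thus $D_n\le-1$ for all $n$. If the sequence never stops, the heights become negative. If it stops, then $x_J\in\{0,\pm1\}$ and $D_J=0$. Both are impossible.
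\end{proof}

Let $u_j=(\lambda^j-\mu^j)/\sqrt5$, so that $u_0,u_1,u_2,u_3=0,1,3,8$ and $\mu u_j-u_{j-1}=\mu^j>0$.

\begin{lemma}\label{lem:deg}
Define $y_j\in\Q(T)$ by $y_0=0$, $y_1=T$ and $y_{j+1}=y_{j-1}+(-1)^ju_j\rho(y_j)$. Then $\deg y_j=u_j$.
\end{lemma}

\begin{proof}
This is an instance of \eqref{eq:rec}. We have $y_2=-\rho(T)$ and $y_3=T-3\rho(\rho(T))$. The function $\rho(\rho(T))$ has degree $9$ and equals $T/3+O(1)$ at infinity, so $\deg y_3=8$. Thus $\Delta_1=\Delta_2=0$. Also $\Delta_j\ge0$ for $j\ge1$, because $3\deg y_j=\deg(y_{j+1}-y_{j-1})$. By Lemma~\ref{lem:conf} and induction, the $y_j$ with $j\ge1$ are nonconstant and all $\Delta_j$ vanish.
\end{proof}

To express an inequality with the irrational coefficient $\mu$ we use an elliptic curve, much as Cutkosky \cite{Cut} used the square of one. Let $\mathcal E$ be $Y^2=X^3-2$, on which $P_0=(3,5)$ has infinite order. The canonical height $\hat h$ is a positive semidefinite quadratic form on $\mathcal E(\Qb)\otimes\mathbb R$, and $\hat h(P)=h(X(P))+O(1)$ on $\mathcal E(\Qb)$ when suitably normalized \cite[VIII.9]{Sil}. Expanding $\hat h(Q-(1-\mu)P)\ge0$ and using $(1-\mu)^2=\mu$ gives
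\begin{equation}\label{eq:ell}
\hat h(P)-\hat h(P-Q)\le\mu\bigl(\hat h(P+Q)-\hat h(Q)\bigr).
\end{equation}

\begin{lemma}\label{lem:sparse}
There is a system $\Sigma(s,\bar z)$ over $\Z$ such that every solution in $\Ztr$ has $s\in\Z$, and every $s=\pm u_j$ with $j\ge2$ extends to a solution in $\Z$.
\end{lemma}

\begin{proof}
We encode $F\ge0$ by requiring $F$ to be a sum of four squares. Over $\Z$ this is equivalent to the inequality. Over $\Ztr$ it implies the inequality in every embedding.

By a {\it fraction} we mean $\xi=p/q$, where $p,q$ are variables with $q^2\ge1$ and $pp'+qq'=1$ for some $p',q'$. Equations between fractions are encoded by clearing denominators, and inequations by requiring an inverse. Put
\[
h^*(\xi)=\tfrac12\sum_{v\mid\infty}d_v\log|p^2+q^2|_v.
\]
Over $\Ztr$ we have $h\le h^*\le h+\frac12\log2$. An inequality between two sums of values of $h^*$ is encoded by the corresponding inequality between products of the numbers $p^2+q^2$. The encoding implies the inequality over $\Ztr$, and is equivalent to it over $\Z$.

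The system $\Sigma$ involves fractions $a_1,a_2,x_0,\dots,x_3,w$, and points $P,Q,P+Q,P-Q$ of $\mathcal E$ whose coordinates are fractions, with $X(P)\ne X(Q)$. Write $h^*(P)$ for $h^*(X(P))$, and let $w_0$ be a large fixed integer. The conditions are:
\begin{enumerate}
\item $s^2=a_1^2$ and $a_1^2+3a_1a_2+a_2^2=1$;
\item $f(x_n)\ne0$ and $x_{n+1}=x_{n-1}+a_n\rho(x_n)$ for $n=1,2$;
\item $h^*(w_0),h^*(a_1),h^*(a_2)\le h^*(w)$;
\item $h^*(x_{n+1})+h^*(x_{n-1})\le3h^*(x_n)+h^*(w)$ for $n=1,2$;
\item $h^*(x_1)+(2C_1+1)h^*(w)+h^*(P-Q)\le h^*(P)$;
\item $h^*(P+Q)\le h^*(Q)+h^*(x_0)$.
\end{enumerate}

Take a solution in $\Ztr$. By (5), (6) and \eqref{eq:ell},
\[
h(x_1)+(2C_1+1)h^*(w)\le\mu h(x_0)+C_3.
\]
If $h^*(w_0)\ge\max(2,C_3)$, then Lemma~\ref{lem:rigid} applies with $W=2h^*(w)$, so some $a_n$ is $0$. The quantity $a_n^2+3a_na_{n+1}+a_{n+1}^2$ is independent of $n$, so $a_{n+1}=\pm1$. Hence all $a_j$ are rational integers, and so is $s$.

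Now fix $J\ge3$. For a large integer $t$ put $x_n=y_{J-n}(t)$ and $a_n=-(-1)^{J-n}u_{J-n}$. Then (1) and (2) hold with $s=\pm u_{J-1}$. By Lemma~\ref{lem:deg}, $h^*(x_n)=u_{J-n}\log t+O(1)$ as $t\to\infty$. So (3) and (4) hold with an integer $w$ independent of $t$.

Choose a real number $\alpha$ with $u_{J-1}/\mu<\alpha<u_J$. Take $P=mP_0$ and $Q=m'P_0$, where $\sqrt5\,m^2\hat h(P_0)\sim\alpha\log t$ and $m'\sim(1-\mu)m$. Since $3-2\mu=\sqrt5$ and $1-\mu^2=\mu\sqrt5$,
\[
h^*(P+Q)-h^*(Q)\sim\alpha\log t,\qquad h^*(P)-h^*(P-Q)\sim\mu\alpha\log t.
\]
Thus (5) and (6) hold for large $t$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:tr}]
We finish as in \cite{Den}. Require that $s$ and $s'$ both extend to solutions of $\Sigma$, and that
\[
s'=sq,\qquad s\mid 2x+1-q,\qquad s^2\ge4(2x+1)^2+1.
\]
In a solution over $\Ztr$, the numbers $s\ne0$ and $q$ are rational integers. If $x'$ is a conjugate of $x$, then $2(x-x')/s$ is an algebraic integer with all conjugates in $(-1,1)$. So $x=x'$, and $x\in\Z$.

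Conversely, let $x\in\Z$ and $k=2x+1$. Take $s=u_j$ and $s'=u_{kj}$ with $j$ large. Up to the sign of $k$, the quotient $s'/s$ is a sum of $|k|$ powers of $\lambda^{2j}$. Since $\lambda^{2j}-1=\lambda^j\sqrt5\,u_j$, this quotient is an integer congruent to $k$ modulo $s$.
\end{proof}

\section{Proof of our main theorems (Theorems \ref{thm:main} and \ref{thm:K})}

Subject every variable of the system in Proposition~\ref{prop:tr} to the test of Proposition~\ref{prop:int}. The result is an $(R_K,R_\bA)$-test for $\Z$.

Next subject every variable of this test to the test of Proposition~\ref{prop:CM}, modified as in Remark~\ref{rem:tests}(3). We obtain an $(R_K,R_{\bA(i)})$-test for $\Z$. It defines $\Z$ over $R_L$ for every totally real or CM abelian extension $L/K$, since such fields lie in $\bA(i)$. Using Proposition~\ref{prop:ab} in place of Proposition~\ref{prop:CM} gives a definition over $R_{K^{\ab}}$. This proves Theorem~\ref{thm:K}.

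For $K=\Q$ we have $\bA(i)=\Q^{\ab}$, so one system serves all $L$. Clear its denominators. It can be combined into a single equation, because over $\Q^{\ab}$ the pair $F_1=F_2=0$ is equivalent to $F_1^3=2F_2^3$. Unsolvability then follows from unsolvability over $\Z$ \cite{Dav}. This proves Theorem~\ref{thm:main}.\qed

\section{Appendix: Listable sets are diophantine}

\begin{proof}[Proof of Theorem \ref{thm:dprm}]
A diophantine set over $R$ is listable, since $R$ is. It is stable under the open subgroup fixing the coefficients of its definition.

For the converse we may use any listable relation between rational integers, by Theorem~\ref{thm:K} and the fact that such relations are diophantine over $\Z$ \cite{Dav}. Code polynomials $F\in\Z[X]$ by integers. We first show that $F(x)=0$ is a diophantine relation between $x\in R$ and the code of $F$.

With $g$ as in Proposition~\ref{prop:H}, let $F_n$ be the remainder of $F$ on division by $g(X-n)$. It has bounded degree, and its coefficients are computable from $F$ and $n$. Require positive integers $n_0,m,n$ with
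\[
g(x-n_0)\mid m,\qquad g(x-n)\mid F_n(x),\qquad n>M(F,n_0,m),
\]
where the computable function $M$ is specified below. If $F(x)=0$, these conditions can be met.

Conversely, the first condition gives $h(x)\le C(1+\log m)+\log 2n_0$, and the second gives $g(x-n)\mid F(x)$. If $F(x)\ne0$, then
\[
\log n\le h(x-n)+h(x)+\log2\le C\bigl(1+h(F(x))\bigr)+h(x)+\log2.
\]
This bounds $n$ by a computable function of $F$, $n_0$ and $m$, which we take as $M$. With this choice the conditions force $F(x)=0$.

Now let $X\subset R^k$ be listable and stable under $\Gal(K^{\ab}/\Q(\alpha))$, where $\alpha\in R$ and $K\subset\Q(\alpha)$. Put $x_0=\xi_0=\alpha$. Then $(x_1,\dots,x_k)\in X$ if and only if $(x_0,\dots,x_k)$ is conjugate over $\Q$ to $(\xi_0,\dots,\xi_k)$ for some $(\xi_1,\dots,\xi_k)\in X$.

From the $\xi_j$ we compute their minimal polynomials $F^{(j)}\in\Z[X]$, integers $c_j$ such that $\sum c_jX_j$ is injective on the product of the root sets of the $F^{(j)}$, and the minimal polynomial $F\in\Z[X]$ of $\sum c_j\xi_j$. Conjugacy is then equivalent to
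\[
F^{(j)}(x_j)=0\quad(0\le j\le k),\qquad F\Bigl(\sum c_jx_j\Bigr)=0.
\]
The data $(F^{(j)},c_j,F)$ run through a listable set, so $X$ is diophantine.
\end{proof}

\end{document}
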